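\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\lsp}{span}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Observability of Magnetic Schr\"odinger Propagators]{Observability of Magnetic Schr\"odinger Propagators\\ on Tori of Any Dimension}
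\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a flat torus, a magnetic field can keep Schr\"odinger waves away from an open set.
A geometric condition which excludes this was recently found in dimension two.
We find the condition in every dimension: each subtorus, moving under the Lorentz force averaged over it, must reach the observation domain.
For periodic magnetic potentials, we prove that it is necessary and sufficient for observability to hold and to persist under small perturbations.
For fields of arbitrary flux, we prove that it is equivalent to a resolvent estimate, and that it implies observability in any positive time.
\end{abstract}

\maketitle

\section{Introduction}

Consider a flat torus $\T^d=\R^d/\Gamma$ with $d\ge2$, a magnetic potential $A\in C^\infty(\T^d;\R^d)$, and a bounded real potential $V$.
The corresponding Schr\"odinger operator and magnetic field are
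\[
H_{A,V}=(-i\nabla-A)^2+V,\qquad B_{jk}=\partial_jA_k-\partial_kA_j .
\]
This paper studies how $B$ affects the observability of the propagator $e^{-itH_{A,V}}$.

\subsection{Observability and Applications}

Let $\chi\not\equiv0$ be a nonnegative continuous function and let $\omega=\{\chi>0\}$.
The propagator is \emph{$\chi$-observable in time $T$} if there is a constant $C$ such that
\begin{equation}\label{eq:obs}
\|u_0\|_{L^2(\T^d)}\le C\|\chi e^{-itH_{A,V}}u_0\|_{L^2((0,T)\times\T^d)},\qquad u_0\in L^2(\T^d).
\end{equation}
When $A=0$ and $V$ is continuous, no assumption on $\omega$ is needed \cite{AM}.
Le Balc'h, Niu and Sun \cite{LNS} showed that magnetic fields change this picture.
On $\T^2$, they proved that \eqref{eq:obs} holds if $\omega$ meets all closed geodesics along which $B$ has zero mean, and that this condition is almost necessary.
To our knowledge, the following problem has remained open for every $d\ge3$.

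\begin{problem}
Find the geometric condition on $(B,\omega)$ that governs \eqref{eq:obs} on $\T^d$.
\end{problem}

Our answer involves subtori of all dimensions.
Let $\Gamma^*=\{k:k\cdot\Gamma\subset2\pi\Z\}$, and let $\Lambda\subset\Gamma^*$ be a primitive sublattice, that is, $\Lambda=\Gamma^*\cap\lsp\Lambda$.
The subspace $\Lambda^\perp\subset\R^d$ projects onto a closed subtorus $\T_\Lambda$.
We write $f_\Lambda(x)$ for the mean of $f$ over $x+\T_\Lambda$, so that $f_\Lambda$ consists of the Fourier modes of $f$ in $\Lambda$.
With each unit vector $\xi\in\Lambda^\perp$ we associate the \emph{averaged system}
\begin{equation}\label{eq:avg}
\ddot x=\proj_\Lambda\bigl(B_\Lambda(x)\xi\bigr),\qquad \dot x\in\lsp\Lambda,
\end{equation}
where $\proj_\Lambda$ is the orthogonal projection on $\lsp\Lambda$.

\begin{definition}
A solution of \eqref{eq:avg} is \emph{trapped} if $x(s)+\T_\Lambda$ is disjoint from $\omega$ for all $s\in\R$.
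The pair $(B,\omega)$ satisfies the \emph{magnetic geometric control condition} (MGCC) if no averaged system has a trapped solution.
\end{definition}

For $d=2$ this is the condition of \cite{LNS}, whose name we keep; see \S\ref{sec:examples}.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and let $V$ be continuous. The following are equivalent.
\begin{enumerate}
\item The pair $(B,\omega)$ satisfies MGCC.
\item For all smooth $A'$ and continuous $\chi'\ge0$ with $\|A'-A\|_{C^1}+\|\chi'-\chi\|_{C^0}$ small enough, $e^{-itH_{A',V}}$ is $\chi'$-observable in every time $T>0$.
\item For all such $A'$ and $\chi'$, it is $\chi'$-observable in some time $T=T(A',\chi')$.
\end{enumerate}
The implication $(1)\Rightarrow(2)$ holds for every bounded $V$.
\end{theorem}

Thus MGCC describes exactly the interior of the set of observable pairs $(A,\chi)$.
The perturbations cannot be omitted from the equivalence, since for $A=0$ observability holds whether or not MGCC does.
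We do not classify the pairs which are observable in this unstable way.

\subsubsection{Exact Controllability and Eigenfunctions}

Every nonempty open set has the form $\{\chi>0\}$.
The usual duality between observation and control gives the first statement below, and \eqref{eq:obs} applied to eigenfunctions gives the second.

\begin{corollary}
Suppose that $(B,\omega)$ satisfies MGCC and that $V$ is bounded.
\begin{enumerate}
\item For every $T>0$, the equation $i\partial_tu=H_{A,V}u+\mathbf 1_\omega F$ is exactly controllable in $L^2(\T^d)$ in time $T$, with controls $F\in L^2((0,T)\times\T^d)$.
\item The eigenfunctions of $H_{A,V}$ satisfy $\|f\|_{L^2(\T^d)}\le C\|f\|_{L^2(\omega)}$, with $C$ independent of the eigenvalue.
\end{enumerate}
\end{corollary}

\subsubsection{Obstructions for a Fixed Field}

Some trapped solutions destroy observability with no perturbation at all.

\begin{corollary}\label{cor:obstruction}
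Let $V$ be continuous.
\begin{enumerate}
\item If $B\not\equiv0$, then there exists $\chi$ such that \eqref{eq:obs} fails for every $T$.
\item If $d\ge3$, then for $A$ in a dense $G_\delta$ subset of $C^\infty(\T^d;\R^d)$, the estimate \eqref{eq:obs} forces $\omega$ to meet every translate of every subtorus of codimension one.
In particular, it fails for all sufficiently small balls.
\end{enumerate}
\end{corollary}

\subsection{Strategy of Proof}

Our argument has parallels with the cluster decomposition and dimensional reduction of Burq and Zhu \cite{BZhu}, which build on the works of Connes \cite{Connes} and Bourgain \cite{Bourgain}.

\subsubsection{Cluster Decomposition}

In \cite{BZhu}, two frequencies $p$ and $p+k$ are linked when $k$ and $k\cdot p$ are bounded.
Each cluster far from the origin is then parallel to a proper sublattice $\Lambda$, and on it the potential acts through its average $V_\Lambda$.

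A magnetic potential couples $p$ to $p+k$ with strength $|p|$, so these clusters no longer decouple.
We link the two frequencies when $k\cdot p=O(|p|^{1/2})$, which is the width of the resonance of a pendulum of amplitude $|p|$.
The links still generate a proper sublattice $\Lambda$, and only $B_\Lambda$ acts.
The clusters are now large, however, and they carry the classical dynamics \eqref{eq:avg}.
We record all the quantities $k\cdot p/|p|^{1/2}$ in a single limit measure.
This replaces the induction on dimensions, and it requires neither Fourier series of the solution nor normal forms.
For this reason the argument allows nonzero fluxes and is stable under uniform perturbations of $B$.

\subsubsection{Galilean Reduction and Confinement}

For the converse, we approximate $\xi$ by a rational direction.
A Galilean transformation, followed by averaging, reduces the equation to a semiclassical one on a torus of dimension $d-1$.
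A $C^1$-small change of $A$ turns any trapped solution into a potential well or an elliptic periodic orbit, and either of these confines waves.

\subsection{Historical Review and Comparison}

On a compact manifold, the free propagator is observable from open sets which meet every geodesic (Lebeau \cite{Lebeau}).
That tori need no such assumption goes back to Jaffard \cite{Jaffard} and Komornik \cite{Komornik}.
Electric potentials were treated in \cite{BBZ,AM,Bourgain,BZhu}, and Le Balc'h and Yu \cite{LY} obtained quantitative bounds by the cluster method.
For fields with nonzero flux, Morin and Rivi\`ere \cite{MoR} proved quantum unique ergodicity on $\T^2$ under a geometric condition on $B$.
See Lechaux \cite{Lechaux} for long-time magnetic dynamics, and Table~\ref{table} for a summary.

\begin{table}[htb]\small
\begin{tabular}{c|c|c|c}
References & $d$ & Field & Conclusion\\ \hline
\cite{Komornik,AM} & any & $A=0$ & every open set observes\\
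\cite{BZhu} & any & $A=0$ & classes of measurable sets observe\\
\cite{MoR} & $2$ & nonzero flux & eigenfunctions equidistribute\\
\cite{LNS} & $2$ & periodic $A$ & MGCC sufficient, almost necessary\\ \hline
Theorem~\ref{thm:main} & $\ge2$ & periodic $A$ & MGCC $\Leftrightarrow$ stable observability\\
Theorem~\ref{thm:criterion} & $\ge2$ & any flux & MGCC $\Leftrightarrow$ resolvent estimate\\ \hline
\end{tabular}
\medskip
\caption{Results on flat tori.}\label{table}
\end{table}

Several of our tools have antecedents.
Splitting limit measures along resonant lattices is the second microlocal method of Anantharaman and Maci\`a \cite{AM}.
Averaged systems with one degree of freedom appear in the work of Maci\`a and Rivi\`ere \cite{MaR} on strong electric potentials, and in \cite{LNS}, to which the scale $|p|^{1/2}$ and the two-dimensional form of \eqref{eq:res} are due.
The passage from resolvent estimates to observability follows \cite{BZw,Miller}.
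Confinement near elliptic orbits is classical \cite{Ralston}.
The two lemmas of the appendix are variants of Rifford's closing lemma for geodesics \cite{Rifford} and of Franks' lemma \cite{Franks}; we prove the versions that we need.

\subsection{Paper Organization and Notations}

The general statements are collected in \S\ref{sec:results}, where we deduce the results above.
They are proved in \S\ref{sec:sufficiency} and \S\ref{sec:confinement}.
Appendix~\ref{sec:closing} contains the perturbation arguments for classical trajectories.

We write $\|\cdot\|$ for $L^2$ norms and operator norms, and inner products are linear in the first variable.
A \emph{cutoff} is a function $\zeta\in C_c^\infty((-1,1);[0,1])$ equal to $1$ near $0$.

\section{Main Results and Examples}\label{sec:results}

\subsection{Main Criterion}

To allow nonzero fluxes, fix a smooth unitary connection on a Hermitian line bundle over $\T^d$, and let $\Pi$ be $-i$ times the covariant derivative.
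Locally $\Pi=-i\nabla-A$.
The field $B$ is globally defined by $[\Pi_j,\Pi_k]=iB_{jk}$, so MGCC still makes sense.

\begin{theorem}\label{thm:criterion}
The pair $(B,\omega)$ satisfies MGCC if and only if there exist $C,\lambda_0\ge1$ such that
\begin{equation}\label{eq:res}
\|u\|\le C\lambda^{-1/4}\|(\Pi^2-\lambda)u\|+C\|\chi u\|,\qquad u\in H^2,\quad\lambda\ge\lambda_0 .
\end{equation}
In this case there exists $\epsilon>0$ with the following property.
If $A_1\in C^\infty(\T^d;\R^d)$ and a continuous $\chi'\ge0$ satisfy $\|\mathrm dA_1\|_{C^0}+\|\chi'-\chi\|_{C^0}<\epsilon$, and if $V$ is bounded, then the propagator of $(\Pi-A_1)^2+V$ is $\chi'$-observable in every time $T>0$.
\end{theorem}

\subsection{Confining Sets}

We return to periodic potentials $A$.
If $\xi\in\Lambda^\perp$, then $\xi\cdot\nabla A_\Lambda=0$, and \eqref{eq:avg} becomes
\begin{equation}\label{eq:newton}
\ddot x=\nabla W(x),\qquad W=\xi\cdot A_\Lambda .
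\end{equation}
We call an open set $\cO$ \emph{confining for $A$} if, for every continuous $V$ and all $T,\delta>0$, there exists $u_0$ with
\[
\|u_0\|=1,\qquad \sup_{0\le t\le T}\|e^{-itH_{A,V}}u_0\|_{L^2(\T^d\setminus\cO)}<\delta .
\]
For such a set, \eqref{eq:obs} implies
\begin{equation}\label{eq:lower}
\sup_\cO\chi\ge C^{-1}T^{-1/2}.
\end{equation}

\begin{theorem}\label{thm:confinement}
Let $\Lambda,\xi,W$ be as in \eqref{eq:newton}, and let $\cO\ne\T^d$ be a nonempty open set invariant under $\T_\Lambda$.
\begin{enumerate}
\item If $\sup_\cO W>\max_{\partial\cO}W$, then $\cO$ is confining for $A$.
\item If a solution of \eqref{eq:avg} stays in a compact subset of $\cO$, then $\cO$ is confining for smooth potentials arbitrarily $C^1$-close to $A$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:criterion} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is trivial.
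Suppose that \eqref{eq:avg} has a trapped solution.
For small $\epsilon>0$, Theorem~\ref{thm:confinement}(2) applies to
$\cO=\{x:\max_{x+\T_\Lambda}\chi<\epsilon\}$.
The function $\chi'=\max(\chi-\epsilon,0)$ vanishes on $\cO$, so (3) fails by \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obstruction}]
If $B\not\equiv0$, there are $k\ne0$ and a unit vector $\xi\perp k$ such that $\xi\cdot\widehat A(k)\ne0$.
For $\Lambda=\Gamma^*\cap\R k$, the function $W$ is not constant.
Take $\min W<c<\max W$.
Then $\{W>c\}$ is confining, and $\chi=\max(c-W,0)$ proves (1).

For (2), let $\Lambda=\Z k$ be primitive, and write the component of $A_\Lambda(x)$ orthogonal to $k$ as $a_k(k\cdot x)$.
For fixed $\theta$, the map $A\mapsto(a_k'(\theta),a_k''(\theta))\in(k^\perp)^2$ is linear, continuous and onto.
Since $d\ge3$, for $A$ in a dense $G_\delta$ set these two vectors are independent for all primitive $k$ and all rational $\theta$.
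We can then choose a unit $\xi\perp k$ with $\xi\cdot a_k'(\theta)=0$ and $\xi\cdot a_k''(\theta)<0$.
By Theorem~\ref{thm:confinement}(1), all thin slabs around $\{k\cdot x\equiv\theta \bmod 2\pi\}$ are confining.
Hence the maximum of $\chi$ on this set is at least $C^{-1}T^{-1/2}$.
By continuity, the same is true for every real $\theta$.
\end{proof}

\subsection{Examples}\label{sec:examples}

If $d=2$, only lattices of rank one matter, and a trapped solution moves in a compact arc of the circle $\T^2/\T_\Lambda$.
The force must vanish somewhere on this arc, and conversely each of its zeros is a solution.
So MGCC says that $B_{12}$ has nonzero mean on every closed geodesic which misses $\omega$.

In any dimension, MGCC holds if $\omega$ meets every geodesic, but it is weaker than this.
For instance, let $\T^d\setminus\omega$ be a thin tube around a closed geodesic of direction $\xi$, along which $B\xi$ has nonzero mean.
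The only translated subtori of positive dimension in the tube are the parallel geodesics.
The averaged force on them is close to a nonzero constant, so no solution is trapped.

\section{Observability under the Control Condition}\label{sec:sufficiency}

This section proves Theorem~\ref{thm:criterion}.
In \S\S\ref{sec:observables}--\ref{sec:reduction}, the parameter $\hbar$ runs through a sequence tending to zero.
The connection may depend on $\hbar$, provided that its field $B^\hbar$ converges uniformly to the smooth field $B$.
We still denote it by $\Pi$, and we set $H=\Pi^2$.

\subsection{Asymptotically Commuting Observables}\label{sec:observables}

For $z\in\R^d$, the unitary operator $T_z=e^{iz\cdot\Pi}$ is the parallel transport from $x+z$ to $x$.
It satisfies
\begin{equation}\label{eq:transport}
T_zf=f(\cdot+z)T_z,\qquad
[\Pi,T_z]=-\Bigl(\int_0^1B^\hbar(\cdot+\sigma z)z\dd\sigma\Bigr)T_z .
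\end{equation}
The second identity follows by differentiating $T_{\sigma z}\Pi T_{-\sigma z}$ in $\sigma$.
With Duhamel's formula, it gives $\|[T_z,T_{z'}]\|=O(|z||z'|)$.
Introduce the self-adjoint operators
\[
\Xi_j=\hbar^2\Pi_j\quad(1\le j\le d),\qquad Y_k=\hbar\,k\cdot\Pi\quad(k\in\Gamma^*).
\]
By a \emph{profile} we mean an element of $C_c^\infty(\R)$, or a multiple of $(s+iR)^{-m}$ with $R>0$ and $m\ge1$ an integer.
A profile can be written $g(s)=\int\widehat g(\tau)e^{i\tau s}\dd\tau$, where $|\widehat g|$ has finite moments of all orders.
Thus $g(Y_k)=\int\widehat g(\tau)T_{\tau\hbar k}\dd\tau$ preserves $H^1$, and so does $g(\Xi_m)$.
By \eqref{eq:transport} and dominated convergence, we have in operator norm
\begin{equation}\label{eq:comm}
[\Pi_j,g(Y_k)]=i\hbar\,(Bk)_j\,g'(Y_k)+o(\hbar),\qquad[\Pi_j,g(\Xi_m)]=O(\hbar^2).
\end{equation}
Moreover, profiles of the $\Xi_j$, profiles of the $Y_k$, and smooth functions of $x$ commute with one another up to $o(1)$.

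Let $\dot\R=\R\cup\{\infty\}$ be the one-point compactification, and consider the compact metrizable space
\[
X=\T^d\times\dot\R^d\times\dot\R^{\Gamma^*},\qquad\text{with coordinates }\bigl(x,\xi,(\eta_k)_{k\in\Gamma^*}\bigr).
\]
Let $\mathfrak A$ be the $C^*$-algebra of bounded sequences of operators, modulo those tending to zero in norm.
The functional calculi of $x$, $\Xi_j$ and $Y_k$ are unital $*$-homomorphisms into $\mathfrak A$ with commuting ranges.
By Gelfand's theorem, they combine into a unital $*$-homomorphism
\[
\Op:C(X)\to\mathfrak A,\qquad f(x)\mapsto f,\quad g(\xi_j)\mapsto g(\Xi_j),\quad g(\eta_k)\mapsto g(Y_k).
\]
We also write $\Op(a)$ for any sequence in this class.
Given a normalized sequence $u=u_\hbar$, we can extract a subsequence and find a probability measure $\mu$ on $X$, its \emph{limit measure}, such that
\[
\langle\Op(a)u,u\rangle\to\int a\dd\mu,\qquad a\in C(X).
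\]
If $\Op(a)=0$, then $\Op(|a|^2)=0$, and $a$ vanishes on the support of $\mu$.

A \emph{monomial} is a function
\[
a=f(x)\prod_{j=1}^d\phi_j(\xi_j)\prod_{\nu=1}^rg_\nu(\eta_{k_\nu}),
\]
where $f$ is smooth, $\phi_j\in C_c^\infty(\R)$, $r\ge0$, and the $g_\nu$ are profiles.
Let $G_a$ be the product of the corresponding operators in this order.
Let $Z$ be one of the $\Xi_j$ or $Y_{k_\nu}$, and let $z$ be the matching coordinate.
By \eqref{eq:comm}, moving $Z$ next to its own profile costs $O(\hbar)$. Hence
\begin{equation}\label{eq:absorb}
ZG_a\text{ and }G_aZ\text{ are bounded, and both represent }\Op(za).
\end{equation}
We call the monomial \emph{admissible} if $f=e^{il\cdot x}$, where $l=\sum c_\nu k_\nu$ for some chosen integers $c_\nu$.
We then define $\cL a\in C(X)$ by
\[
\cL a=\sum_{\nu=1}^r\Bigl(ic_\nu\eta_{k_\nu}a+\bigl(k_\nu\cdot B(x)\xi\bigr)\partial_\nu a\Bigr),
\]
where $\partial_\nu$ replaces $g_\nu$ by $g_\nu'$.

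\begin{lemma}\label{lem:comm}
If $a$ is admissible, then uniformly for $u\in H^2$ with $\|u\|+\|\hbar^2\Pi u\|\le3$,
\[
\frac{i\hbar}2\bigl(\langle G_au,Hu\rangle-\langle G_aHu,u\rangle\bigr)=\langle\Op(\cL a)u,u\rangle+o(1).
\]
\end{lemma}

\begin{proof}
With $C_j=[\Pi_j,G_a]$, the left-hand side equals
\[
\frac{i\hbar}2\sum_j\bigl(\langle C_ju,\Pi_ju\rangle+\langle C_j\Pi_ju,u\rangle\bigr).
\]
By \eqref{eq:comm} and Leibniz's rule,
$C_j=l_jG_a+i\hbar\sum_\nu(Bk_\nu)_jG_{\partial_\nu a}+o(\hbar)$.
The remainder contributes $o(\hbar^2)\|\Pi u\|=o(1)$.
We apply \eqref{eq:absorb} to the other two terms, using $\hbar\,l\cdot\Pi=\sum c_\nu Y_{k_\nu}$ for the first and $-(Bk_\nu)\cdot\xi=k_\nu\cdot B\xi$ for the second.
\end{proof}

\subsection{Cluster Structure}

For a primitive $\Lambda$ of rank less than $d$, let $X_\Lambda\subset X$ be the Borel set of points such that $\xi$ is a unit vector of $\Lambda^\perp$ and, for some $\eta\in\lsp\Lambda$,
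\[
\eta_k=k\cdot\eta\quad(k\in\Lambda),\qquad\eta_k=\infty\quad(k\notin\Lambda).
\]
We use $(x,\xi,\eta)$ as coordinates on $X_\Lambda$.
These countably many disjoint sets are our clusters.

\begin{lemma}\label{lem:cluster}
If $\|(\hbar^4H-1)u\|\to0$, then $\mu$ is carried by $\bigcup_\Lambda X_\Lambda$.
\end{lemma}

\begin{proof}
Since $\sum\|\Xi_ju\|^2\to1$, Chebyshev's inequality shows that $\xi\in\R^d$ almost everywhere.
For $\phi=\prod\phi_j(\xi_j)$, two applications of \eqref{eq:absorb} give
\[
\int(|\xi|^2-1)\phi\dd\mu=\lim\langle G_\phi u,(\hbar^4H-1)u\rangle=0 .
\]
Hence $|\xi|=1$ on the support of $\mu$.

Take $a=\phi(\xi)g_1(\eta_k)g_2(\eta_l)$ with $g_1,g_2\in C_c^\infty(\R)$. We have
\[
G_a=(Y_{k+l}+i)^{-1}(Y_k+Y_l+i)G_a,\qquad(k\cdot\Xi)G_a=\hbar Y_kG_a .
\]
By \eqref{eq:absorb}, on the support of $\mu$,
\[
a=\frac{\eta_k+\eta_l+i}{\eta_{k+l}+i}\,a,\qquad(k\cdot\xi)\,a=0 .
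\]
Thus, wherever $\eta_k$ and $\eta_l$ are finite, $\eta_{k+l}=\eta_k+\eta_l$ and $k\cdot\xi=0$.
We also have $\eta_0=0$, and $\eta_{mk}=m\eta_k$ for integers $m\ne0$, because $Y_{mk}=mY_k$.
At each point of the support, $\{k:\eta_k\ne\infty\}$ is therefore a primitive sublattice orthogonal to $\xi$, on which $k\mapsto\eta_k$ is additive.
\end{proof}

\subsection{Dimensional Reduction}\label{sec:reduction}

Let $\mu_\Lambda$ be the restriction of $\mu$ to $X_\Lambda$.

\begin{proposition}\label{prop:invariance}
If $\hbar\|(H-\hbar^{-4})u\|\to0$, then each $\mu_\Lambda$ is invariant under the translations of $x$ by $\T_\Lambda$, and under the flow of
\[
\cL_\Lambda=\eta\cdot\partial_x+\proj_\Lambda\bigl(B_\Lambda(x)\xi\bigr)\cdot\partial_\eta .
\]
\end{proposition}

\begin{proof}
In Lemma~\ref{lem:comm} we may replace $H$ by $H-\hbar^{-4}$. This gives
\begin{equation}\label{eq:stationary}
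\int\cL a\dd\mu=0\qquad\text{for all admissible }a .
\end{equation}
Let $\psi$ be a monomial independent of $x$.
Apply \eqref{eq:stationary} to $a=e^{il\cdot x}\psi\,(\eta_l+iR)^{-1}$, with coefficient $c_\nu=1$ for the last factor and $c_\nu=0$ for the others.
We get
\[
\int\frac{\eta_l}{\eta_l+iR}\,e^{il\cdot x}\psi\dd\mu=O(R^{-1}).
\]
As $R\to\infty$, the fraction converges boundedly to the indicator of $\{\eta_l=\infty\}$.
Hence the image of $\mathbf 1_{\{\eta_l=\infty\}}e^{il\cdot x}\mu$ under the projection forgetting $x$ is zero.
Since $X_\Lambda$ is defined without reference to $x$, it follows that
\begin{equation}\label{eq:nonres}
\int e^{il\cdot x}\psi(\xi,\eta)\dd\mu_\Lambda=0\qquad\text{for $l\notin\Lambda$ and all bounded Borel $\psi$.}
\end{equation}
This is the invariance under $\T_\Lambda$.

Next, let $k_1,\dots,k_r$ be a basis of $\Lambda$, and let $a$ be an admissible monomial built on this basis, with $l\in\Lambda$ and $g_\nu\in C_c^\infty(\R)$.
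Then $\cL a$ vanishes on $X_{\Lambda'}$ unless $\Lambda'\supset\Lambda$.
For a finite set $F\subset\Gamma^*\setminus\Lambda$ and a cutoff $\zeta$, the function
\[
a\prod_{k\in F}\bigl(1-\zeta(\eta_k/R)\bigr)
\]
is a linear combination of admissible monomials, with coefficients $c_\nu=0$ for the new factors.
The derivatives of these factors are $O(R^{-1})$.
We apply \eqref{eq:stationary}, let $R\to\infty$, and then let $F$ exhaust $\Gamma^*\setminus\Lambda$.
By Lemma~\ref{lem:cluster}, the result is $\int\cL a\dd\mu_\Lambda=0$.
By \eqref{eq:nonres}, we may replace $B$ by $B_\Lambda$ in this integral, so that
\[
\int\cL_\Lambda a\dd\mu_\Lambda=0 .
\]
For $l\notin\Lambda$, the same identity is immediate from \eqref{eq:nonres}.
By density it holds for all $a\in C_c^1(X_\Lambda)$.
As $\cL_\Lambda$ is a smooth complete vector field, $\mu_\Lambda$ is invariant under its flow.
\end{proof}

\begin{corollary}\label{cor:uniform}
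Under MGCC, there exist $\epsilon,C,\lambda_0$ such that \eqref{eq:res} holds with $\Pi$ replaced by $\Pi-A_1$, whenever $\|\mathrm dA_1\|_{C^0}<\epsilon$.
\end{corollary}

\begin{proof}
Otherwise there are connections with $B^\hbar\to B$ uniformly, energies $\lambda=\hbar^{-4}\to\infty$, and normalized $u$ such that
$\hbar\|(H-\hbar^{-4})u\|+\|\chi u\|\to0$.
By Lemma~\ref{lem:cluster}, some $\mu_\Lambda$ is nonzero.
Since $\int\chi^2\dd\mu=0$, its support in $X_\Lambda$ lies above $\T^d\setminus\omega$.
By Proposition~\ref{prop:invariance}, any point of this support is the initial datum of a trapped solution.
\end{proof}

\subsection{Uniqueness-Compactness Argument}

We first convert \eqref{eq:res} into an estimate for the propagator.

\begin{lemma}\label{lem:time}
Let $H$ be a self-adjoint operator which satisfies \eqref{eq:res} in place of $\Pi^2$.
There exists $C'$ such that, for $T>0$, $L\ge2\lambda_0$, and $u_0$ in the range of $\mathbf 1_{[L,\infty)}(H)$,
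\[
\|u_0\|\le C'L^{-1/4}T^{-1}\|u_0\|+C'T^{-1/2}\|\chi e^{-itH}u_0\|_{L^2((0,T)\times\T^d)} .
\]
\end{lemma}

\begin{proof}
For $w$ in this range and in the domain of $H$, and for all $\tau\in\R$,
\[
\|w\|\le2CL^{-1/4}\|(H-\tau)w\|+C\|\chi w\| .
\]
This follows from \eqref{eq:res} if $\tau\ge L/2$, and from the spectral theorem otherwise.
Fix a nonzero $\rho\in C_c^\infty((0,1))$ and take $w(\tau)=\int e^{it\tau}\rho(t/T)e^{-itH}u_0\dd t$.
Up to a unimodular factor, $(H-\tau)w(\tau)$ is the same integral with $T^{-1}\rho'$ in place of $\rho$.
Plancherel's theorem in $\tau$ gives the claim.
\end{proof}

Assume MGCC and let $H=(\Pi-A_1)^2+V$.
After decreasing $\epsilon$ and increasing $\lambda_0$, the errors due to $\chi'-\chi$ and to $V$ are absorbed in Corollary~\ref{cor:uniform}.
Here only $\lambda_0$ depends on $V$.
Thus Lemma~\ref{lem:time} applies to $H$ and $\chi'$.
For each $T>0$, choosing $L$ large gives
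\begin{equation}\label{eq:weak}
\|u_0\|\le C_T\|\chi'e^{-itH}u_0\|_{L^2((0,T)\times\T^d)}+C_T\|\mathbf 1_{(-\infty,L)}(H)u_0\|,\qquad u_0\in L^2 .
\end{equation}

We remove the finite rank term by the method of Bardos, Lebeau and Rauch \cite{BLR}.
Let $\mathscr N_T$ be the space of data whose observation on $(0,T)$ vanishes.
These spaces decrease with $T$, and have finite dimension by \eqref{eq:weak}.
Hence $\mathscr N_{T_1}=\mathscr N_{T_2}$ for some $0<T_1<T_2\le T$.
This space is invariant under $e^{-itH}$ for $0\le t\le T_2-T_1$, and so for all $t$.
If it were nonzero, it would contain an eigenfunction vanishing on the nonempty open set $\{\chi'>0\}$.
Locally, eigenfunctions satisfy $|\Delta f|\le C(|f|+|\nabla f|)$, so this contradicts the unique continuation theorem of Aronszajn \cite{Aronszajn}.
Therefore $\mathscr N_T=\{0\}$.

If observability failed, a normalized sequence with observations tending to zero would have a weak limit point in $\mathscr N_T$.
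This limit would be nonzero by \eqref{eq:weak}, which is impossible.

\subsection{Necessity for the Resolvent Estimate}

To complete the proof of Theorem~\ref{thm:criterion}, suppose that $x(s)$ is a trapped solution for $(\Lambda,\xi^0)$.
The connection is now fixed and $H=\Pi^2$.
Choose $\vartheta\in\Lambda^\perp$ with $k\cdot\vartheta\ne0$ for all $k\in\Gamma^*\setminus\Lambda$.
In a local trivialization, set
\[
u_0=\hbar^{-d/4}\rho\Bigl(\frac{x-x(0)}{\hbar^{1/2}}\Bigr)e^{ip\cdot x},\qquad
p=\hbar^{-2}\xi^0+\hbar^{-3/2}\vartheta+\hbar^{-1}\dot x(0),
\]
where $\rho\in C_c^\infty(\R^d)$ is normalized.
Then $\|(\Pi-p)u_0\|=O(\hbar^{-1/2})$ and $\|(\hbar^4H-1)u_0\|\to0$.
The limit measure of $u_0$ is the Dirac mass at $z_0=(x(0),\xi^0,\dot x(0))\in X_\Lambda$.

Let $u(s)=e^{-is\hbar H/2}u_0$.
Along a subsequence, $\langle\Op(a)u(s),u(s)\rangle$ converges weakly-$*$ in $L^\infty(\R_s)$ to $\int a\dd\mu_s$, where the $\mu_s$ are probability measures.
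By Lemma~\ref{lem:comm}, for admissible $a$ and almost all $s$,
\begin{equation}\label{eq:evolution}
\int a\dd\mu_s=a(z_0)+\int_0^s\!\!\int\cL a\dd\mu_\sigma\dd\sigma .
\end{equation}
Taking $a=\phi(\xi)$ shows that $\xi=\xi^0$ almost everywhere.
Taking $a=\phi(\xi)\zeta(\eta_k/R)$ with $R\to\infty$ shows that the mass of $\{\eta_k\ne\infty\}$ is conserved.
The relations found in the proof of Lemma~\ref{lem:cluster} then place $\mu_s$ on $X_\Lambda$.

For $l\notin\Lambda$ and $a=e^{il\cdot x}\psi\,(\eta_l+i)^{-1}$, we have $a=0$ and $\cL a=ie^{il\cdot x}\psi$ on $X_\Lambda$.
So $\mu_s$ satisfies \eqref{eq:nonres} for almost all $s$.
For $l\in\Lambda$, we may consequently replace $\cL$ by $\cL_\Lambda$ in \eqref{eq:evolution}.
Thus the image of $\mu_s$ in $X_\Lambda/\T_\Lambda$ solves the Liouville equation of a smooth complete vector field, with a Dirac mass as initial datum.
By uniqueness, $\mu_s$ lies above $x(s)+\T_\Lambda$. Hence
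\[
\int_0^S\|\chi u(s)\|^2\dd s\to0\qquad\text{for every }S>0 .
\]
If \eqref{eq:res} held, we could apply Lemma~\ref{lem:time}, with $L=\hbar^{-4}/2$ and $T=S\hbar/2$, to the datum $\mathbf 1_{[L,\infty)}(H)u_0=u_0+o(1)$.
In the limit this gives $1\le4C'/S$, which is false for large $S$.
Theorem~\ref{thm:criterion} is proved.

\section{Confinement of Schr\"odinger Waves}\label{sec:confinement}

This section proves Theorem~\ref{thm:confinement}.
Since $\|e^{-itH_{A,V}}-e^{-itH_{A,V'}}\|\le|t|\|V-V'\|_{C^0}$, it is enough to check confinement for smooth $V$.

\subsection{Galilean Reduction}\label{sec:galilean}

Assume for now that $\xi$ is \emph{rational}, that is, parallel to a vector of $\Gamma$, and that $\Lambda=\Gamma^*\cap\xi^\perp$.
Then $M=\T^d/\T_\Lambda$ is a flat torus of dimension $d-1$, and we view functions on $M$ as functions on $\T^d$.
Let $D=-i\xi\cdot\nabla$, and let $P$ be the component of $-i\nabla$ orthogonal to $\xi$.

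Call a smooth function $f$ \emph{oscillating} if $f_\Lambda=0$.
The operator $D$ is invertible on such functions.
After a change of gauge which leaves $A_\Lambda$ unchanged, we may therefore assume that
\[
A=W\xi+A_0+A_1,\qquad A_0,A_1\perp\xi,
\]
where $A_0$ is defined on $M$ and $A_1$ is oscillating.
Choose $p\in\Gamma^*$ tending to infinity at bounded distance from the ray $\R_+\xi$.
Write $p=\hbar^{-2}\xi+c$, with $c\perp\xi$ bounded.
Then $e^{-ip\cdot x}H_{A,V}e^{ip\cdot x}-\hbar^{-4}$ equals
\begin{equation}\label{eq:boost}
\widetilde H=2\hbar^{-2}D+D^2-2WD+h-2A_1\cdot P+r .
\end{equation}
Here $r$ is an oscillating function, bounded in $C^\infty$, and
\[
h=(P+c-A_0)^2-2\hbar^{-2}W+U,\qquad U=W^2+(|A_1|^2+V)_\Lambda .
\]
The operator $h$ restricts to a self-adjoint elliptic operator on $M$.

\begin{proposition}\label{prop:galilean}
Let $v_0\in C^\infty(M)$ satisfy $\|(\hbar P)^\gamma v_0\|=O(1)$ for every multi-index $\gamma$.
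Then, uniformly for $0\le t\le T$,
\[
\|e^{-it\widetilde H}v_0-e^{-ith}v_0\|=O(\hbar).
\]
\end{proposition}

\begin{proof}
Let $\cD^m$ be the class of operators from $C^\infty(M)$ to $C^\infty(\T^d)$ given by finite sums $\hbar^m\sum f_\gamma(\hbar P)^\gamma$, with $f_\gamma$ bounded in $C^\infty(\T^d)$.
We call such an operator oscillating if all its coefficients are.
If $Q\in\cD^m$, then $[h,Q]\in\cD^{m-1}$, because $\hbar^2h$ is a scalar semiclassical differential operator.
If $Q$ is oscillating, so are $[h,Q]$ and $(D^2-2WD)Q$.

Let $F=D^{-1}A_1$ and $Q_1=\hbar^2F\cdot P\in\cD^1$.
The term $2\hbar^{-2}DQ_1=2A_1\cdot P$ cancels the term $-2A_1\cdot P$ of \eqref{eq:boost}.
Furthermore, by symmetry in the indices,
\[
-2(A_1\cdot P)Q_1\equiv-\sum_{j,k}D(F_jF_k)\,(\hbar P_j)(\hbar P_k)\pmod{\cD^1},
\]
and the right-hand side is oscillating.
Hence $\widetilde H(1+Q_1)-(1+Q_1)h\equiv Z$ modulo $\cD^1$, for an oscillating $Z\in\cD^0$.
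Adding the corrector $-\frac12\hbar^2D^{-1}Z\in\cD^2$ to $Q_1$, we obtain $Q\in\cD^1$ such that
\[
\widetilde H(1+Q)-(1+Q)h\in\cD^1 .
\]
Let $v=e^{-ith}v_0$.
The norms $\|(\hbar^2h)^jv\|$ are conserved, so ellipticity gives $\|(\hbar P)^\gamma v\|=O(1)$ uniformly in $t$.
Therefore $Qv$ and $(i\partial_t-\widetilde H)(1+Q)v$ are both $O(\hbar)$ in $L^2$, and Duhamel's formula concludes the proof.
\end{proof}

\subsection{Almost Conserved Observables}

Consider the equation $\ddot y=\nabla W(y)$ on $M$.
We call a periodic trajectory \emph{nonresonant elliptic} if its linearized Poincar\'e map, within its energy level, has eigenvalues $e^{\pm i\theta_j}$, where $\theta_j\in\R$ and
\[
\sum m_j\theta_j\notin2\pi\Z\qquad\text{for all integers $m_j$ with }0<\sum|m_j|\le8 .
\]
These eigenvalues are simple, so the condition is open among symplectic matrices.

\begin{proposition}\label{prop:confine}
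In the setting of \S\ref{sec:galilean}, let $\cO\subsetneq M$ be open and nonempty.
Suppose that $\sup_\cO W>\max_{\partial\cO}W$, or that $\cO$ contains a nonresonant elliptic periodic trajectory.
Then the preimage of $\cO$ in $\T^d$ is confining for $A$.
\end{proposition}

\begin{proof}
We use the semiclassical Weyl quantization $b\mapsto b^w$ on the flat torus $M$; see \cite[Ch.~4 and \S5.3]{Zworski}.
We have $h=2\hbar^{-2}q_\alpha^w+U$, where
\[
q_\alpha(y,\eta)=\tfrac12|\eta+\alpha'-\alpha_0A_0(y)|^2-W(y),\qquad\alpha=(\alpha_0,\alpha')=(\hbar,\hbar c)\to0 .
\]
We first construct symbols $0\le b\le1$, supported in a fixed compact subset of $T^*\cO$ and equal to $1$ on a ball of radius comparable to $\hbar^{1/4}$, such that
\begin{equation}\label{eq:symbol}
\partial^\gamma b=O(\hbar^{-|\gamma|/4}),\qquad\partial^\gamma\{q_\alpha,b\}=O(\hbar^{5/4-|\gamma|/4}).
\end{equation}

In the first case, take $b=\mathbf 1_\cO(y)\,\zeta\bigl((q_\alpha+\sup_\cO W)/\delta\bigr)$, with a cutoff $\zeta$ and a fixed positive $\delta<\sup_\cO W-\max_{\partial\cO}W$.
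This symbol is smooth and $\{q_\alpha,b\}=0$.

In the second case, let $E$ be the energy of the orbit, and fix a transverse hypersurface $\Sigma\subset T^*M$ with return map $\mathcal P_\alpha$.
For $(\alpha,e)$ near $(0,E)$, the restriction of $\mathcal P_\alpha$ to $\Sigma\cap\{q_\alpha=e\}$ is symplectic.
It has a nonresonant elliptic fixed point which depends smoothly on $(\alpha,e)$.
Birkhoff's normal form \cite[App.~7]{Arnold} provides symplectic coordinates $z$, centered at this point and smooth in $(\alpha,e)$, in which the map agrees up to $O(|z|^6)$ with one preserving $|z|^2$.
So $I_0=|z|^2$ satisfies $I_0\circ\mathcal P_\alpha-I_0=O(|z|^7)$.

At the point reached from $\sigma\in\Sigma$ after a time $t$ smaller than the return time, define
\[
I_\alpha=(1-\kappa(t))I_0(\sigma)+\kappa(t)I_0(\mathcal P_\alpha\sigma)+(q_\alpha-E)^2,
\]
where $\kappa$ increases smoothly from $0$ to $1$ in the middle third of the period.
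Let $\mathcal C_\alpha$ be the periodic orbit of $q_\alpha$ with energy $E$.
Near $\mathcal C_0$, the function $I_\alpha$ is smooth, also with respect to $\alpha$, and
\[
I_\alpha\asymp\dist(\cdot,\mathcal C_\alpha)^2,\qquad\{q_\alpha,I_\alpha\}=O\bigl(\dist(\cdot,\mathcal C_\alpha)^7\bigr).
\]
Thus $b=\zeta(\hbar^{-1/2}I_\alpha)$ satisfies \eqref{eq:symbol}.

In the Weyl expansion of $[q_\alpha^w,b^w]$, the terms of even order vanish.
The first order term is $O(\hbar^{9/4})$ by \eqref{eq:symbol}.
The term of order $j\ge3$ is $O(\hbar^{3j/4})$, since derivatives of $q_\alpha$ cause no loss.
Also $\|[U,b^w]\|=O(\hbar^{3/4})$. Altogether,
\[
\|[h,b^w]\|=O(\hbar^{1/4}).
\]
Let $v_0$ be a normalized wave packet of width $\hbar^{1/2}$, centered at the center of the ball where $b=1$, and let $v=e^{-ith}v_0$.
Then $\langle b^wv_0,v_0\rangle\to1$, and hence $\langle b^wv,v\rangle\to1$ uniformly on $[0,T]$.
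Since $\|b^w\|\le1+o(1)$, this implies $\|v-b^wv\|\to0$.
Finally $\|\mathbf 1_{M\setminus\cO}b^w\|\to0$ by the support condition, so the mass of $v$ outside $\cO$ tends to zero.
By Proposition~\ref{prop:galilean}, the same holds for $e^{-itH_{A,V}}(e^{ip\cdot x}v_0)$.
\end{proof}

\subsection{Approximation by Rational Directions}

Let $\Lambda,\xi,W,\cO$ now be as in Theorem~\ref{thm:confinement}.
Rational directions are dense in the unit sphere of $\Lambda^\perp$, and no $k\in\Gamma^*\setminus\Lambda$ is orthogonal to the whole of $\Lambda^\perp$.
So there are rational unit vectors $\xi_n\in\Lambda^\perp$ with $\xi_n\to\xi$, such that $\Lambda_n=\Gamma^*\cap\xi_n^\perp$ contains $\Lambda$ and has no other element of length at most $n$.
Since $A$ is smooth,
\[
W_n=\xi_n\cdot A_{\Lambda_n}\to W\qquad\text{in }C^1(\T^d).
\]
Both $W$ and $\cO$ descend to $M_n=\T^d/\T_{\Lambda_n}$.

In case (1), we have $\sup_\cO W_n>\max_{\partial\cO}W_n$ for large $n$, and Proposition~\ref{prop:confine} applies with $\xi_n$.

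In case (2), the given solution projects to a trajectory of $\ddot y=\nabla W(y)$ on $M_n$ which stays in a compact subset of $\cO$.
By Lemmas~\ref{lem:closing} and~\ref{lem:elliptic} below, there exists $W'\in C^\infty(M_n)$, arbitrarily $C^1$-close to $W$, which has a strict local maximum or a nonresonant elliptic periodic trajectory in $\cO$.
Set
\[
A'=A+(W'-W_n)\xi_n .
\]
Then $\xi_n\cdot A'_{\Lambda_n}=W'$.
Proposition~\ref{prop:confine}, applied to $\cO$ or to a small ball around the maximum, shows that $\cO$ is confining for $A'$.
Choosing first $n$ and then $W'$, we make $\|A'-A\|_{C^1}$ as small as we wish.
This proves Theorem~\ref{thm:confinement}.

\appendix

\section{Perturbation of Trapped Trajectories}\label{sec:closing}

Let $M$ be a flat torus of dimension $n\ge1$ and let $W\in C^\infty(M)$.
Trajectories are solutions of $\ddot y=\nabla W(y)$; they conserve $E=\frac12|\dot y|^2-W(y)$.
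We call a trajectory \emph{regular} if its velocity never vanishes.

A regular trajectory cannot pass through a point with two opposite velocities, since by reversibility it would stop halfway between the two passages.
Hence, if a compact segment of it is injective in phase space, its self-intersections are nontangential, and therefore finite in number.
The same holds for a regular periodic trajectory over its minimal period.
Points visited only once are called \emph{simple}.

\begin{lemma}\label{lem:closing}
Suppose that a trajectory stays in a compact subset $K$ of an open set $\cO\subsetneq M$.
Then there are smooth functions, arbitrarily $C^1$-close to $W$, which have in $\cO$ either a strict local maximum or, with $n\ge2$, a regular periodic trajectory.
\end{lemma}

\begin{proof}
If $K$ contains a critical point $y_0$, subtract $R|y-y_0|^2\zeta(|y-y_0|/\sigma)$ from $W$.
For a fixed large $R$ this creates a strict local maximum, and the change is $O(\sigma)$ in $C^1$.
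When $n=1$ this case always occurs, because no trajectory stays in a compact arc on which $W'\ne0$.
We assume from now on that $n\ge2$ and that $K$ contains no critical point.

\emph{Step 1: an almost closed segment.}
The closure of the orbit in phase space is compact and invariant, so it contains a recurrent orbit.
Near a point where the velocity of the latter is nonzero, choose Euclidean coordinates $(s,w)\in\R\times\R^{n-1}$ in which it is a graph $w=c_*(s)$, $|s|\le3\rho$, traversed with $\dot s>0$.
Nearby graphs are trajectories of energy $E$ exactly when they solve a smooth equation $c''=G_E(s,c,c')$.
We call $c''-G_E(s,c,c')$ the \emph{defect} of $c$.

Let $\epsilon>0$.
By recurrence, the orbit later runs along a second graph which is $\epsilon$-close to $c_*$ in $C^2$.
The initial data of nonregular trajectories form a smooth image of $\R\times M$, which is a null set since $n+1<2n$.
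After a slight change of the initial datum, we thus have a regular segment in $\cO$, of some energy $E$, which begins with a graph $c_1$ and ends with a graph $c_2$, both $2\epsilon$-close to $c_*$ in $C^2$.

If this segment is not injective in phase space, it is periodic and we are done.
Otherwise, choose $s_+\in(\rho,2\rho)$ and $s_-\in(-2\rho,-\rho)$ such that $(s_+,c_1(s_+))$ and $(s_-,c_2(s_-))$ are simple.
Let $S$ be the part of the segment running from the first of these points to the second.

\emph{Step 2: a connecting arc.}
On $[s_-,s_+]$, set
\[
c=c_0+\beta v,\qquad c_0=(1-\kappa)c_2+\kappa c_1 .
\]
Here $\kappa$ is a fixed smooth function increasing from $0$ to $1$ within $[-\rho,\rho]$, the smooth function $\beta$ is positive inside the interval and flat at its ends, and $v\in\R^{n-1}$.
For small $v$ the defect is $O(\epsilon)$, and the graph of $c$ closes $S$ smoothly inside $\cO$.

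At an interior tangency of this graph with $S$, the relevant branch of $S$ is locally a graph $w=e(s)$, and $v$ is a critical value of $(e-c_0)/\beta$.
By Sard's theorem, we may choose $v$ so that there is no such tangency.
Since the endpoints are simple, the arc then meets $S$ at only finitely many interior parameters $s_i$.

Let $\tilde c_i$ solve $c''=G_E$ with the same value and derivative as $c$ at $s_i$.
Near $s_i$, replace $c$ by
\[
c+\zeta\bigl((s-s_i)/\sigma\bigr)(\tilde c_i-c).
\]
We have $(\tilde c_i-c)^{(j)}=O(\epsilon|s-s_i|^{2-j})$ for $j\le2$.
So the defect remains $O(\epsilon)$, uniformly in $\sigma$, and it now vanishes near $s_i$.
By nontangency, the distance from $(s,c(s))$ to $S$ was bounded below near $s_i$ by a positive multiple of $|s-s_i|$.
Hence no new intersection appears when $\sigma$ is small.

\emph{Step 3: the potential.}
Parametrize the resulting closed curve $y(t)$ by the law $\frac12|\dot y|^2=E+W(y)$.
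Then $f=\ddot y-\nabla W(y)$ is orthogonal to $\dot y$.
It vanishes on $S$, and on the connecting arc it is bounded by a constant times the defect.
Thus $f=O(\epsilon)$, and its support is a compact set of simple points.
In normal coordinates along this set, define
\[
W_1(y(t)+z)=\zeta(|z|/\sigma')\,f(t)\cdot z,\qquad z\perp\dot y(t),
\]
and extend $W_1$ by zero.
For small $\sigma'$, this function is smooth, its support avoids the other branches of the curve, and $\|W_1\|_{C^1}=O(\epsilon)$.
Since $\nabla W_1(y(t))=f(t)$ for all $t$, the curve is a regular periodic trajectory of $W+W_1$.
\end{proof}

\begin{lemma}\label{lem:elliptic}
If $n\ge2$, every regular periodic trajectory of $W$ is a nonresonant elliptic periodic trajectory of some smooth functions arbitrarily $C^1$-close to $W$.
\end{lemma}

\begin{proof}
Choose a short arc of simple points and a smooth orthonormal frame of $\dot y^\perp$ along it.
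For a smooth symmetric matrix $Q(t)$ supported in this arc, add to $W$ the function
\[
y(t)+z\mapsto\tfrac12\zeta(|z|/\sigma)\,Q(t)z\cdot z,\qquad z\perp\dot y(t).
\]
The trajectory is preserved, and the new linearized flow does not depend on $\sigma$.
The perturbation tends to zero in $C^1$ as $\sigma\to0$, however large $Q$ is.
It therefore suffices to show that, as $Q$ varies, the linearized Poincar\'e maps are dense in the symplectic group.

A variation preserving the energy can be shifted along the flow so that $\delta y\perp\dot y$.
Then $\delta y$ and the normal part of $\delta\dot y$ are symplectic coordinates.
For $S$ symmetric and $N$ invertible, write
\[
L(S)=\begin{pmatrix}I&0\\S&I\end{pmatrix},\qquad J(N)=\begin{pmatrix}0&N\\-N^{-T}&0\end{pmatrix}.
\]
The symplectic matrices whose upper right block is $N$ are exactly the products $L(S')J(N)L(S)$.

Take four close times $t_1<\dots<t_4$ in the arc.
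The unperturbed transfer matrix from $t_i$ to $t_{i+1}$ has upper right block $N_i=(t_{i+1}-t_i)(I+o(1))$, which is invertible.
When $Q$ approximates $\sum Q_i\delta_{t_i}$, its effect converges to the insertion of $L(Q_i)$ at time $t_i$.
Hence we can approximate every transfer matrix of the form
\[
L(S_4)J(N_3)L(S_3)J(N_2)L(S_2)J(N_1)L(S_1),
\]
with arbitrary symmetric $S_i$.
Its upper right block is
\[
N_3\bigl(S_3\,N_2S_2N_2^T-I\bigr)N_2^{-T}N_1 .
\]
By a theorem of Frobenius (see \cite{Bosch}), every real square matrix is a product of two real symmetric matrices.
So $S_2$ and $S_3$ can be chosen to make this block any invertible matrix.
Varying $S_1$ and $S_4$, we obtain all symplectic matrices with invertible upper right block, and these are dense.
The rest of the orbit multiplies them by fixed symplectic matrices, which preserves density.
\end{proof}

\end{document}
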